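\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\renewcommand{\P}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\Q}{\mathbb Q}
\newcommand{\1}{\mathbf 1}
\newcommand{\A}{\mathcal A}
\newcommand{\cL}{\mathcal L}
\newcommand{\F}{\mathcal F}
\newcommand{\Weyl}{\mathrm{Weyl}}
\newcommand{\ba}{\mathbf a}
\newcommand{\bb}{\mathbf b}
\newcommand{\fc}{\mathfrak c}
\newcommand{\fl}{\mathfrak l}
\newcommand{\fm}{\mathfrak m}

\title{Scaling limits of arbitrarily many non-intersecting random walks}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We find the scaling limit of the highest paths in a stationary system of $d$ non-intersecting random walks on $\Z$ confined by a convex potential. The steps may have any symmetric log-concave distribution, and no determinantal structure is assumed. When the force at the edge is small and nearly constant, the highest paths converge to the Airy line ensemble. In particular the top path has GUE Tracy--Widom fluctuations. There is no upper bound on $d$, so the walks below the edge may be densely packed. For walks above a wall with area tilt $\lambda$, the convergence holds whenever $\lambda\to0$ and $d\to\infty$, at any rates.
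\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper concerns $d$ random walks on $\Z$ that are forbidden to meet or change order and are held in place by a convex potential. For a few special step distributions such systems are determinantal, and explicit formulas show that their highest paths fluctuate like the largest eigenvalues of a Hermitian Brownian motion. The same behavior is expected for any reasonable steps. Our main result proves this for every symmetric log-concave step distribution, with no upper bound on the number of walks. After centering and scaling, the highest paths converge to the Airy line ensemble.

Our starting point is a theorem of Hoffman, Rizzolo and Slivken \cite{HRS}. They showed that the $d$ increasing subsequences of a uniform permutation avoiding $(d+1)\cdots21$ converge to the eigenvalues of a traceless Hermitian Brownian bridge. They stressed that these paths, unlike most non-intersecting paths with a random matrix limit, had no known integrable structure. In place of exact formulas they used the theory of random walks in cones \cite{DW}, applied to a walk in the Weyl chamber. That theory needs a fixed dimension. It reaches Dyson's finite system \cite{Dyson}, but not the universal limits of random matrix theory, which appear only as $d\to\infty$. This leaves the question of whether non-integrable walks in the Weyl chamber stay in the random matrix class when the dimension is large.

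For integrable walks the answer is known, see for example \cite{PS,Joh,FS,DNV}. For general steps it has been known when there are very few walks compared with the number of steps. Baik and Suidan \cite{BS} gave the first result of this kind. Denisov, FitzGerald and Wachtel \cite{DFW} obtained the Airy line ensemble when the number of walks grows more slowly than the power $3/50$ of the number of steps. In such regimes the whole system is close to a system of Brownian motions. This is false when the walks occupy a positive fraction of the available sites, since they then collide constantly and the bulk depends on the details of the model. Ferrari, Pr\"ahofer and Spohn \cite{FPS} argued on physical grounds that the edge should be universal even then, viewing the paths as the ledges of a crystal. We know of no earlier proof of this for general steps.

The characterization theorem of Aggarwal and Huang \cite{AH} identifies the Airy line ensemble, up to a random shift, from its Gibbs property and its parabolic shape. To use it one must first show that the top path fluctuates on the correct scale, and afterwards rule out the shift. Both facts are usually supplied by an exact formula, as in \cite{ACH}. We obtain both from one correlation inequality, which holds for every $d$ and requires no information about the bulk.

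\section{Main Results}

\subsection{From potentials to paths}
A function $\Z\to(-\infty,\infty]$ is \emph{convex} if it is finite exactly on an interval and has nondecreasing increments there. A function $f\ge0$ is \emph{log-concave} if $-\log f$ is convex. We write $\nabla f(x)=f(x+1)-f(x)$. Two functions are fixed throughout the paper.
\begin{itemize}
\item The \emph{step distribution} $p$ is a symmetric log-concave probability mass function on $\Z$ with $p(1)>0$. Its variance is $\sigma^2$.
\item The \emph{repulsion} $\chi:\Z\to[0,1]$ is nondecreasing and log-concave. It satisfies $\chi(r)=0$ for $r\le0$, $\chi(1)>0$, and $\chi(r)=1$ for all large $r$.
\end{itemize}
For example, $p$ may be uniform on $\{-R,\dots,R\}$, or proportional to $e^{-\beta|x|}$ or $e^{-\beta x^2}$. The choice $\chi(r)=\1\{r>0\}$ just conditions the walks to remain in
\[\Weyl_d=\{x\in\Z^d:x_1>\dots>x_d\}.\]

Let $d\ge1$. A \emph{potential} is a convex function $U$ that tends to $\infty$ at $\pm\infty$ and is finite at $d$ or more sites. For a finite interval $I\subset\Z$, give the paths $x=(x_i(t))_{i\le d,\,t\in I}$ the weight
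\begin{equation}\label{weight}
w_I(x)=\prod_{i\le d}\ \prod_{t,t+1\in I}p\big(\nabla x_i(t)\big)\ \prod_{i<d}\ \prod_{t\in I}\chi\big(x_i(t)-x_{i+1}(t)\big)\ \prod_{i\le d}\ \prod_{t\in I}e^{-U(x_i(t))},
\end{equation}
and let $\P_I$ be the probability measure proportional to $w_I$. As $I\uparrow\Z$, the measures $\P_I$ converge to the law of a stationary reversible Markov chain $X=(X_1,\dots,X_d)$ on $\Weyl_d$ (Lemma \ref{chain}). We extend $X$ to real times by linear interpolation. The \emph{edge} of the system is the median
\[m=\max\{y\in\Z:\P(X_1(0)\ge y)\ge1/2\}.\]

\subsection{The Airy line ensemble}
The Airy line ensemble $\A=(\A_1,\A_2,\dots)$ is the stationary family of ordered continuous curves on $\R$ whose finite-dimensional distributions are determinantal with the extended Airy kernel \cite{PS,CH}. It is the limit of the top curves of Dyson Brownian motion as the dimension grows. The variable $\A_1(0)$ has the GUE Tracy--Widom distribution function $F_2$ \cite{TW}, which is continuous and strictly increasing. Let $\fm$ be its median.

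\begin{theorem}\label{main}
For each $N$, let $X^N$ be the system of $d_N$ walks in a potential $U_N$, and let $m_N$ be its edge. Suppose that there are positive numbers $\lambda_N\to0$ such that
\begin{equation}\label{linear}
\lim_{N\to\infty}\lambda_N^{-1}\,\nabla U_N\big(m_N+\lfloor x\lambda_N^{-1/3}\rfloor\big)=1\qquad\text{for every }x\in\R.
\end{equation}
Set
\[h_N=\Big(\frac{\sigma^2}{2\lambda_N}\Big)^{1/3},\qquad \tau_N=\Big(\frac{2}{\sigma^2\lambda_N^2}\Big)^{1/3}.\]
Then $d_N\to\infty$, and
\[\left(\frac{X^N_k(\tau_Nt)-m_N}{h_N}\right)_{k\ge1,\ t\in\R}\ \xrightarrow{\ \mathrm{dist}\ }\ \big(\A_k(t)-\fm\big)_{k\ge1,\ t\in\R}\]
for uniform convergence on compact sets of $(k,t)$. In particular,
\[\P\big(X_1^N(0)\le m_N+sh_N\big)\to F_2(s+\fm)\qquad\text{for every }s\in\R.\]
\end{theorem}

Condition \eqref{linear} includes the requirement that the values of $U_N$ in it are eventually finite. It says that the force is nearly constant on the scale of the fluctuations. Nothing beyond convexity is asked of $U_N$ elsewhere. The scales $h_N$ and $\tau_N$ depend on $p$ only through $\sigma^2$, and they do not depend on $\chi$. We verify \eqref{linear} in two standard settings.

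\begin{corollary}[Area tilts]\label{area}
Let $U_N(x)=\lambda_Nx$ for $x\ge1$ and $U_N(x)=\infty$ for $x\le0$. If $\lambda_N\to0$ and $d_N\to\infty$, at any rates, then the conclusion of Theorem \ref{main} holds.
\end{corollary}

\begin{corollary}[Power-law potentials]\label{power}
Fix $\alpha>0$ and $\kappa\ge1$. Let $d_N=\lfloor\alpha N\rfloor$ and $U_N(x)=|x/N|^\kappa$. Then the conclusion of Theorem \ref{main} holds with $\lambda_N=\kappa m_N^{\kappa-1}N^{-\kappa}$.
\end{corollary}

For instance, with $N$ walks and area tilt $1/N$, the top walk has Tracy--Widom fluctuations of size $(\sigma^2N/2)^{1/3}$ and decorrelates on the time scale $N^{2/3}$.

\subsection{Connection to previous results}
Let $Z$ be a Hermitian Brownian bridge on $[0,1]$. As a function of $\log(t/(1-t))$, the matrix $Z(t)/\sqrt{t(1-t)}$ is a stationary Ornstein--Uhlenbeck process. Its eigenvalues are non-intersecting Brownian motions in a quadratic potential. Apart from the trace condition, this is the limit found in \cite{HRS} for fixed $d$. Corollary \ref{power} with $\kappa=2$ treats the lattice versions of this stationary process, with $d$ proportional to the width of the potential well.

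Ioffe, Velenik and Wachtel \cite{IVW} proved that a fixed number of area-tilted ordered walks converges to the Dyson Ferrari--Spohn diffusion as $\lambda\to0$. Ferrari and Shlosman \cite{FSh} then let $d\to\infty$ in that diffusion and found the Airy$_2$ process, with the facets of the three-dimensional Ising model in mind. Dimitrov and Serio \cite{DS} extended this to the whole line ensemble. These results give an iterated limit. Corollary \ref{area} gives every joint limit for our class of steps, including $d\asymp1/\lambda$ and $d\gg1/\lambda$.

Theorem \ref{main} is about systems in equilibrium, and stationarity is used in its proof. It does not cover the permutations of \cite{HRS}, bridges without a potential, or the Doob transforms of \cite{DFW}. It also gives no formula for $m_N$, which in general depends on all of $p$ and $\chi$.

\section{Outline}

Write $A^N_k$ for the $k$th rescaled walk. The proof has four steps.
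\begin{itemize}
\item Each walk has diffusive increments, with a constant that does not depend on $d$ or $U$ (Lemma \ref{increments}).
\item A walk far above the next one falls along a parabola, which diffusive increments do not allow. Hence the gaps at the edge are of order $h_N$ (Lemma \ref{gap}).
\item The probability that two walks are above a level is at most the square of the probability that one walk is (Lemma \ref{BK}). If $A^N_1$ fluctuated much more than the gap below it, these two probabilities would be nearly equal. So $A_1^N$ is tight (Proposition \ref{tight}).
\item Every subsequential limit has the Brownian Gibbs property, so by \cite{AH} it is the Airy line ensemble plus a random shift. A random shift would make the top curve positively correlated with the deep curves, and Lemma \ref{BK} forbids this.
\end{itemize}

Section \ref{notation} sets up notation. Section \ref{inequalities} proves the inequalities, which hold for all $d$ and $U$. Section \ref{tightness} proves tightness, and Section \ref{limit} proves Theorem \ref{main} and its corollaries. Section \ref{windowproof} is auxiliary and proves an invariance principle for a fixed number of walks.

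\section{Notation}\label{notation}

\subsection{Defining the chain}
For $x,y\in\Z^d$ let
\[v(x)=\Big(\prod_{i<d}\chi(x_i-x_{i+1})\prod_{i\le d}e^{-U(x_i)}\Big)^{1/2},\qquad K(x,y)=v(x)\prod_{i\le d}p(y_i-x_i)\,v(y),\]
and let $S=\{x:v(x)>0\}\subset\Weyl_d$. Since $U$ grows at least linearly, $v\in\ell^2(S)$.

\begin{lemma}\label{chain}
The operator $K$ on $\ell^2(S)$ has a simple top eigenvalue $\Lambda$ with a positive unit eigenvector $\phi$. As $I\uparrow\Z$, the finite-dimensional distributions of $\P_I$ converge to those of the stationary reversible chain with invariant law $\phi^2$ and transition probabilities $K(x,y)\phi(y)/(\Lambda\phi(x))$.
\end{lemma}

\begin{proof}
The kernel $K$ is symmetric, and it is Hilbert--Schmidt because $K(x,y)\le v(x)v(y)$. Its diagonal is positive. It is irreducible, since any two points of $S$ are joined by moves of one coordinate by $\pm1$. By the Perron--Frobenius theorem, $\Lambda=\|K\|$ is a simple eigenvalue with a positive eigenvector and $-\Lambda$ is not an eigenvalue. Hence $\Lambda^{-n}K^nv\to\langle v,\phi\rangle\phi$ in $\ell^2(S)$. If $I=[a-n,b+n']$, the marginal of $\P_I$ on $[a,b]$ is
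\[\frac{(K^nv)(x(a))\,\prod_{t=a}^{b-1}K(x(t),x(t+1))\,(K^{n'}v)(x(b))}{\langle v,K^{n+n'+b-a}v\rangle}.\]
This converges to $\Lambda^{a-b}\phi(x(a))\prod_{t=a}^{b-1}K(x(t),x(t+1))\,\phi(x(b))$.
\end{proof}

The last formula shows that $X$ has the following \emph{Gibbs property}. The conditional law of finitely many of the variables $X_i(t)$, given all the others, is proportional to the product of those factors in \eqref{weight} that involve them.

\subsection{Rescaled paths}
In the setting of Theorem \ref{main} we usually drop the subscript $N$ from $d,U,m,\lambda,h$ and $\tau$. We also round $\tau$ up to an integer. This changes time by a factor tending to $1$, which does not affect the theorem. We then have
\begin{equation}\label{scales}
\sigma^2\tau/h^2\to2,\qquad\lambda h\tau\to1.
\end{equation}
Put
\[A^N_k(t)=h^{-1}\big(X^N_k(\tau t)-m\big)\quad\text{for }k\le d,\qquad A^N_k\equiv-\infty\quad\text{for }k>d.\]

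\subsection{Walks in a window}
Fix integers $k,M\ge1$. Let $V$ be convex, let $\ba,\bb\in h^{-1}\Weyl_k$, and let $Y_{k+1}$ be an integer-valued path on $[-M\tau,M\tau]$. We also allow $Y_{k+1}\equiv-\infty$, with $\chi(\infty)=1$. Write $g(t)=h^{-1}Y_{k+1}(\tau t)$. Give the paths $Y=(Y_1,\dots,Y_k)$ with $Y(-M\tau)=h\ba$ and $Y(M\tau)=h\bb$ the weight
\[\prod_{i\le k}\ \prod_{-M\tau\le t<M\tau}p(\nabla Y_i(t))\ \prod_{i\le k}\ \prod_{|t|<M\tau}e^{-V(Y_i(t))}\chi\big(Y_i(t)-Y_{i+1}(t)\big).\]
Let $\Q_N[V;\ba,\bb,g]$ be the resulting law of $(h^{-1}Y(\tau t))_{|t|\le M}$.

The continuum version depends on a number $\gamma>0$. Let $B_i(t)=\gamma t^2+\beta_i(t)$, where the $\beta_i$ are independent Brownian bridges on $[-M,M]$ of variance $2$ per unit time, with endpoints chosen so that $B(-M)=\ba$ and $B(M)=\bb$. Let $\Q[\gamma;\ba,\bb,g]$ be the law of $B$ conditioned on $B_1>\dots>B_k>g$. Under either law, $B$ denotes the sample path.

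\begin{lemma}\label{window}
Let $V_N$ be convex, with $V_N(0)=0$ and $\lambda^{-1}\nabla V_N(\lfloor hx\rfloor)\to\gamma$ for every $x\in\R$. Let $\ba_N\to\ba$ and $\bb_N\to\bb$, where $\ba$ and $\bb$ have strictly decreasing coordinates. Suppose either that $g_N\equiv g\equiv-\infty$, or that $g_N\to g$ uniformly with $g(-M)<a_k$ and $g(M)<b_k$. Then $\Q_N[V_N;\ba_N,\bb_N,g_N]$ is well defined for large $N$ and converges weakly to $\Q[\gamma;\ba,\bb,g]$.
\end{lemma}

The proof is in Section \ref{windowproof}.

\section{Inequalities for walks in the Weyl chamber}\label{inequalities}

We use the four functions theorem of Ahlswede and Daykin \cite{AD}. It states that if $f_1,\dots,f_4:\Z^n\to[0,\infty)$ satisfy $f_1(x)f_2(y)\le f_3(x\vee y)f_4(x\wedge y)$ for all $x$ and $y$, then
\[\sum f_1\sum f_2\le\sum f_3\sum f_4 .\]
Here $\vee$ and $\wedge$ act coordinatewise. The version for $\Z^n$ follows from the finite version by restricting to boxes.

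Let $J(x)$ be any product of log-concave functions of differences of two coordinates of $x$, such as the factors $p$ and $\chi$ in \eqref{weight}. Then
\begin{equation}\label{lattice}
J(x)J(y)\le J(x\vee y)J(x\wedge y).
\end{equation}
Indeed, in each factor the two differences on the right lie between the two on the left and have the same sum.

\subsection{Monotonicity}
For $\psi,\psi':\Z\to[0,\infty)$, write $\psi\preceq\psi'$ if $\psi(x)\psi'(y)\le\psi(y)\psi'(x)$ whenever $x>y$. This relation is preserved under products. It holds in each of the following cases:
\begin{itemize}
\item $\psi=\psi'$;
\item $\psi=1$ and $\psi'$ is nondecreasing, or $\psi$ is nonincreasing and $\psi'=1$;
\item $\psi=\1_{\{a\}}$ and $\psi'=\1_{\{a'\}}$ with $a\le a'$;
\item $\psi=\chi(\cdot-g)$ and $\psi'=\chi(\cdot-g')$ with $g\le g'$.
\end{itemize}
The next lemma is a form of Holley's inequality \cite{Holley}. By the list above, it shows that raising endpoints, raising a floor or removing a ceiling raises the walks.

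\begin{lemma}\label{mono}
Let $\mu$ and $\mu'$ be probability measures on $\Z^n$ proportional to $J(x)\prod_j\psi_j(x_j)$ and $J(x)\prod_j\psi'_j(x_j)$. If $\psi_j\preceq\psi_j'$ for every $j$, then $\mu(E)\le\mu'(E)$ for every increasing event $E$.
\end{lemma}

\begin{proof}
By \eqref{lattice}, $\mu(x)\mu'(y)\le\mu'(x\vee y)\mu(x\wedge y)$. Apply the four functions theorem to $\mu\1_E$, $\mu'$, $\mu'\1_E$ and $\mu$.
\end{proof}

\subsection{A correlation inequality}
The following is an inequality of van den Berg--Kesten type. Ganguly and Hegde \cite{GH} use such an inequality between the top two curves to study upper tails of line ensembles.

\begin{lemma}\label{BK}
For $1\le k<d$ and $r,s\in\R$,
\[\P\big(X_1(0)>r,\ X_{k+1}(0)>s\big)\le\P\big(X_1(0)>r\big)\,\P\big(X_k(0)>s\big).\]
In particular, $\P(X_2(0)>s)\le\P(X_1(0)>s)^2$.
\end{lemma}

\begin{proof}
By Lemma \ref{chain} it is enough to prove this under $\P_I$. Let $\tilde\P_I$ be the law of $d-1$ walks in the same potential.

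Given the whole path $X_1$, the law of $(X_2,\dots,X_d)$ is $\tilde\P_I$ reweighted by the nonincreasing factors $\chi(X_1(t)-\cdot)$ on its top walk. Given $X_d$, the law of $(X_1,\dots,X_{d-1})$ is $\tilde\P_I$ reweighted by the nondecreasing factors $\chi(\cdot-X_d(t))$ on its bottom walk. Two applications of Lemma \ref{mono} give
\[\P_I\big(X_{k+1}(0)>s\mid X_1\big)\le\tilde\P_I\big(X_k(0)>s\big)\le\P_I\big(X_k(0)>s\big).\]
Integrate over $\{X_1(0)>r\}$. For the last assertion take $k=1$ and $r=s$.
\end{proof}

\subsection{Increments}
We first show that the constraints do not make a single step larger. The proof uses the lattice inequality that defines $L^\natural$-convexity in \cite{Murota}.

\begin{lemma}\label{onestep}
Let $\xi$ have distribution $p$. Then $\E\,(X_k(1)-X_k(0))^4\le\E\,\xi^4$ for every $k\le d$.
\end{lemma}

\begin{proof}
Let $I=[-T,T+1]$, and let $w$ be the weight $w_I$ with the factor $p(x_k(1)-x_k(0))$ deleted. It is summable. For an integer $c\ge0$, let $x\pm c$ denote the shift of all coordinates. We claim that
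\begin{equation}\label{Lnat}
w(x)w(y)\le w\big((x-c)\vee y\big)\,w\big(x\wedge(y+c)\big).
\end{equation}
The factors $p$ and $\chi$ are invariant under shifts, so for them this is \eqref{lattice} applied to $x-c$ and $y$. For a factor $e^{-U}$, consider the two values $x,y$ of the relevant coordinate. If $x-c\le y$, they are exchanged. Otherwise they are replaced by $x-c$ and $y+c$, which lie in $[y,x]$ and have the same sum. Convexity of $U$ finishes the proof of \eqref{Lnat}.

Let $q(u,u')$ be the sum of $w(x)$ over all $x$ with $(x_k(0),x_k(1))=(u,u')$. The reflection $t\mapsto1-t$ shows that $q$ is symmetric. Fix $a\ge1$ and take $c=a-1$. Suppose that the pair $(x_k(0),x_k(1))$ is $(u,u+a)$ and the corresponding pair for $y$ is $(u+a,u)$. Then the pairs for the two configurations on the right of \eqref{Lnat} are $(u+a,u+1)$ and $(u,u+a-1)$. The four functions theorem, in the variables $x-c$ and $y$, gives
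\[q(u,u+a)^2\le q(u+1,u+a)\,q(u,u+a-1).\]
Take square roots, sum over $u$, and apply the Cauchy--Schwarz inequality. We find that $Q(a)=\sum_uq(u,u+a)$ satisfies $Q(a)\le Q(a-1)$.

Under $\P_I$, the law of $X_k(1)-X_k(0)$ is proportional to $p(a)Q(|a|)$. Since $Q$ is nonincreasing, $\E[\xi^4Q(|\xi|)]\le\E[\xi^4]\,\E[Q(|\xi|)]$. This proves the bound under $\P_I$. Let $T\to\infty$ and use Fatou's lemma.
\end{proof}

\begin{lemma}\label{increments}
There is a constant $C$, depending only on $p$, such that for all $d$, $U$, $k\le d$ and $n\ge1$,
\[\E\,(X_k(n)-X_k(0))^4\le Cn^2.\]
\end{lemma}

\begin{proof}
We use the forward--backward martingale decomposition of Lyons and Zheng \cite{LZ}. Let $b(x)=\E[X_k(1)-X_k(0)\mid X(0)=x]$, and set
\[D_t=X_k(t)-X_k(t-1)-b(X(t-1)),\qquad D_t^*=X_k(t-1)-X_k(t)-b(X(t)).\]
The $D_t$ are martingale differences. By reversibility, the $D^*_t$ are martingale differences in reversed time. Lemma \ref{onestep} gives $\|b(X(t))\|_4\le\|\xi\|_4$ and $\|D_t\|_4,\|D_t^*\|_4\le2\|\xi\|_4$. Moreover
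\[2\big(X_k(n)-X_k(0)\big)=\sum_{t=1}^nD_t-\sum_{t=1}^nD_t^*+b(X(0))-b(X(n)).\]
By Burkholder's inequality, each sum has $L^4$ norm at most a constant times $\sqrt n\,\|\xi\|_4$.
\end{proof}

\section{Paths close to the edge}\label{tightness}

From here through Section \ref{mainproof} we assume the hypotheses of Theorem \ref{main}. By Lemma \ref{increments} and \eqref{scales},
\begin{equation}\label{kolm}
\E\,\big(A_k^N(t)-A^N_k(s)\big)^4\le C(t-s)^2\qquad(k\le d,\ s,t\in\R).
\end{equation}
By Kolmogorov's criterion, the processes $A_k^N-A_k^N(0)$, over all $N$ and $k\le d$, form a tight family in $C(\R)$. It remains to control the heights $A^N_k(0)$. We begin with their differences.

\begin{lemma}\label{gap}
For every $\epsilon>0$ there is an $L>0$ such that, for all $k\ge1$ and $s\in\R$,
\[\limsup_{N\to\infty}\P\big(A_k^N(0)>s,\ A^N_{k+1}(0)\le A^N_k(0)-L\big)\le\epsilon .\]
\end{lemma}

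\begin{proof}
We may assume $k\le d$, since otherwise the event is empty. An integer $M$ and a number $r>0$ will be chosen in terms of $\epsilon$ alone. Let $\F$ be generated by all the walks other than $X_k$, together with the values $X_k(t)$ for $|t|\ge M\tau$. Define
\[z=\max\{A^N_k(-M),A_k^N(M)\},\qquad G=\Big\{z>s-r,\ \max_{|t|\le M}A^N_{k+1}(t)\le z-r\Big\}.\]
Both are $\F$-measurable.

On $G$, compare the conditional law of $X_k$ on $[-M\tau,M\tau]$ with the law obtained by making the following changes:
\begin{itemize}
\item raise both endpoints to $m+hz$;
\item remove the ceiling $X_{k-1}$, if there is one;
\item raise the floor $X_{k+1}$ to the constant $g'=m+hz-\lfloor hr\rfloor$;
\item replace $U(x)$ by $\lambda x/2$.
\end{itemize}
We have $g'\ge m+h(s-2r)$. So for large $N$, \eqref{linear} and convexity give
\[e^{-U(x)}e^{-\lambda y/2}\le e^{-U(y)}e^{-\lambda x/2}\qquad\text{whenever }x>y>g'.\]
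The new floor gives weight zero to every $y\le g'$. Thus the single-site factors of the old and new laws are related by $\preceq$, and by Lemma \ref{mono} the new law is stochastically higher. Translating it down by $m+hz$, we get on $G$ that
\begin{equation}\label{fall}
\P\big(A^N_k(0)<z-M^2/4\mid\F\big)\ge\Q_N\big[\lambda x/2;\,0,0,-\lfloor hr\rfloor/h\big]\big(B(0)<-M^2/4\big).
\end{equation}

By Lemma \ref{window}, the right side converges to $\Q[\frac12;0,0,-r](B(0)<-M^2/4)$. Without the floor, $B(0)$ is Gaussian with mean $-M^2/2$. Hence this limit exceeds $1/2$ once $r$ is large in terms of $M$. For such $r$ and all large $N$, \eqref{fall} and \eqref{kolm} give
\[\P(G)\le2\,\P\big(z-A^N_k(0)>M^2/4\big)\le\frac{4CM^2}{(M^2/4)^4}.\]
Choose $M$ so that the right side is at most $\epsilon/2$.

Now increase $r$, if necessary, so that for all $N$ and $j\le d$,
\[\P\Big(\max_{|t|\le M}|A^N_j(t)-A^N_j(0)|>r\Big)\le\epsilon/4.\]
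Set $L=3r$. Suppose that the event in the lemma occurs and that neither $A^N_k$ nor $A^N_{k+1}$ (if finite) moves by more than $r$ from its value at $0$ on $[-M,M]$. Then $z\ge A_k^N(0)-r>s-r$, and
\[A^N_{k+1}(t)\le A^N_k(0)-2r\le z-r\qquad\text{for }|t|\le M.\]
So $G$ occurs. The three bounds add up to $\epsilon$.
\end{proof}

\begin{proposition}\label{tight}
We have $d_N\to\infty$, and for each $k$ the sequence $A^N_k$ is tight in $C(\R)$.
\end{proposition}

\begin{proof}
Let $u_N(s)=\P(A^N_1(0)>s)$. Lemma \ref{BK} gives $\P(A_2^N(0)>s)\le u_N(s)^2$, and this is trivially true when $d=1$. With $\epsilon$ and $L$ as in Lemma \ref{gap}, it follows that for each $s$,
\[u_N(s+L)\le\P\big(A^N_2(0)>s\big)+\P\big(A_1^N(0)>s+L,\ A^N_2(0)\le s\big)\le u_N(s)^2+\epsilon+o(1).\]
Define
\[u_+=\lim_{s\to\infty}\limsup_{N\to\infty}u_N(s),\qquad u_-=\lim_{s\to-\infty}\liminf_{N\to\infty}u_N(s).\]
Since $L$ does not depend on $s$, we get $u_\pm\le u_\pm^2+\epsilon$ for every $\epsilon>0$. Hence $u_\pm\in\{0,1\}$. The definition of $m$ gives $u_+\le1/2\le u_-$. So $u_+=0$ and $u_-=1$, which says that $A_1^N(0)$ is tight.

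For the lower walks we have $A^N_{k+1}(0)\le A^N_1(0)$, and by Lemma \ref{gap},
\[\limsup_{N\to\infty}\P\big(A^N_{k+1}(0)\le s-L\big)\le\limsup_{N\to\infty}\P\big(A_k^N(0)\le s\big)+\epsilon.\]
By induction on $k$, the variable $A^N_k(0)$ is finite for all large $N$ and is tight. In particular $d_N\to\infty$. Together with \eqref{kolm}, this proves the proposition.
\end{proof}

\section{The scaling limit}\label{limit}

\subsection{Results from the literature}
A sequence $\cL_1>\cL_2>\cdots$ of random continuous functions on $\R$ has the \emph{Brownian Gibbs property} if the following holds for all $i\le j$ and $s<t$. Given everything else, the curves $\cL_i,\dots,\cL_j$ on $[s,t]$ are independent standard Brownian bridges between their endpoints, conditioned to avoid one another, $\cL_{i-1}$ and $\cL_{j+1}$. Here $\cL_0\equiv\infty$.

\begin{theorem}[Aggarwal and Huang \cite{AH}]\label{AHthm}
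Let $\cL$ have the Brownian Gibbs property. Suppose that for every $\epsilon>0$ there is a constant $C_\epsilon$ such that
\[\P\big(|\cL_1(t)+2^{-1/2}t^2|\le\epsilon t^2+C_\epsilon\big)\ge1-\epsilon\qquad\text{for all }t\in\R.\]
Then $\cL$ has the law of $\big(2^{-1/2}(\A_k(t)-t^2+\fl t+\fc)\big)_{k,t}$, where $(\fl,\fc)$ is a pair of real random variables independent of $\A$.
\end{theorem}

\begin{theorem}[Soshnikov \cite{Sos}]\label{Sosthm}
As $y\to\infty$, the number of $k$ with $\A_k(0)>-y$ has mean $\frac2{3\pi}y^{3/2}+O(1)$ and variance $O(\log y)$.
\end{theorem}

Let $\theta_k=(3\pi k/2)^{2/3}$. For fixed $\epsilon>0$, the mean in Theorem \ref{Sosthm} at $y=\theta_k\pm\epsilon$ differs from $k$ by an amount of order $k^{1/3}$. So Chebyshev's inequality gives
\begin{equation}\label{rigid}
\A_k(0)+\theta_k\to0\quad\text{in probability as }k\to\infty.
\end{equation}

\subsection{The Gibbs property in the limit}
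By Proposition \ref{tight}, every subsequence of $A^N$ has a further subsequence that converges in distribution. Fix such a subsequence, with limit $A=(A_1,A_2,\dots)$. By Skorokhod's theorem we may assume that the convergence is almost sure. The curves of $A$ are continuous and weakly ordered. They are also stationary, because $A^N$ is invariant under time shifts in $\tau^{-1}\Z$.

Let $V_N=U(m+\cdot)-U(m)$. By \eqref{linear} and the monotonicity of $\nabla U$, this satisfies the hypothesis of Lemma \ref{window} with $\gamma=1$. Fix $k$ and $M$, and put
\[\ba_N=(A^N_i(-M))_{i\le k},\qquad\bb_N=(A_i^N(M))_{i\le k},\qquad g_N=A^N_{k+1}|_{[-M,M]}.\]
Write $\ba,\bb,g$ for their limits. Let $\F_N$ be generated by the walks of index greater than $k$, together with all the walks at rescaled times outside $(-M,M)$. By the Gibbs property of $X^N$, the conditional law of $(A_1^N,\dots,A_k^N)$ on $[-M,M]$ given $\F_N$ is $\Q_N[V_N;\ba_N,\bb_N,g_N]$.

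\begin{lemma}\label{separate}
For every $k$ and $t$, almost surely $A_k(t)>A_{k+1}(t)$.
\end{lemma}

\begin{proof}
We use induction on $k$. By stationarity we may take $t=0$. Take $M=1$. By the induction hypothesis, which is empty for $k=1$, the vectors $\ba$ and $\bb$ almost surely have strictly decreasing coordinates.

In $\Q_N[V_N;\ba_N,\bb_N,g_N]$, delete the factors involving the floor and keep only the constraint $B_k(0)>g_N(0)$. By Lemma \ref{mono} this lowers the walks. Writing $\Q_N^\circ=\Q_N[V_N;\ba_N,\bb_N,-\infty]$, we get
\[\P\big(A_k^N(0)\le g_N(0)+\epsilon\mid\F_N\big)\le\frac{\Q_N^\circ\big(g_N(0)<B_k(0)\le g_N(0)+\epsilon\big)}{\Q_N^\circ\big(B_k(0)>g_N(0)\big)}.\]
Under $\Q^\circ=\Q[1;\ba,\bb,-\infty]$, the variable $B_k(0)$ has no atoms and is unbounded above. So Lemma \ref{window} and bounded convergence give
\[\P\big(A_k(0)-A_{k+1}(0)<\epsilon\big)\le\E\left[\frac{\Q^\circ\big(g(0)<B_k(0)\le g(0)+\epsilon\big)}{\Q^\circ\big(B_k(0)>g(0)\big)}\right].\]
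The right side tends to $0$ with $\epsilon$.
\end{proof}

\begin{lemma}\label{shift}
The ensemble $A$ has the law of $\A+\fc$, for a real random variable $\fc$ independent of $\A$.
\end{lemma}

\begin{proof}
Fix $k$ and $M$. By Lemma \ref{separate}, the hypotheses of Lemma \ref{window} hold almost surely. Therefore
\[\Q_N[V_N;\ba_N,\bb_N,g_N]\to\Q[1;\ba,\bb,g]\quad\text{weakly, almost surely.}\]
Let $f$ be a bounded continuous function of the top $k$ curves on $[-M,M]$. Let $f'$ be a bounded continuous function of finitely many of the remaining values of the ensemble. Passing to the limit in
\[\E\big[f(A^N)f'(A^N)\big]=\E\big[\Q_N[V_N;\ba_N,\bb_N,g_N](f)\,f'(A^N)\big]\]
shows that the conditional law of $(A_1,\dots,A_k)$ on $[-M,M]$, given the rest of $A$, is $\Q[1;\ba,\bb,g]$.

Set $\cL_i(t)=2^{-1/2}(A_i(t)-t^2)$. We have shown that $\cL_1,\dots,\cL_k$ on $[-M,M]$ are conditionally standard Brownian bridges, conditioned to avoid one another and $\cL_{k+1}$. Conditioning further gives the same statement for any block of these curves on any subinterval. Since $k$ and $M$ are arbitrary, $\cL$ has the Brownian Gibbs property.

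The law of $\cL_1(t)+2^{-1/2}t^2=2^{-1/2}A_1(t)$ does not depend on $t$, so Theorem \ref{AHthm} applies. Thus $A_k(t)$ has the joint law of $\A_k(t)+\fl t+\fc$. By stationarity, both $A_1(t)/t$ and $\A_1(t)/t$ tend to $0$ in probability as $t\to\infty$. Hence $\fl=0$.
\end{proof}

\subsection{Proof of the main theorem}\label{mainproof}

\begin{proof}[Proof of Theorem \ref{main}]
By Proposition \ref{tight} and Lemma \ref{shift}, it remains to show that $\fc=-\fm$ almost surely for every subsequential limit $A=\A+\fc$.

The variables $A_k(0)$ have no atoms, so Lemma \ref{BK} passes to the limit. For every $k$ and $s$ it gives
\[\P\big(A_1(0)>0,\ A_{k+1}(0)+\theta_k>s\big)\le\P\big(A_1(0)>0\big)\,\P\big(A_k(0)+\theta_k>s\big).\]
Let $k\to\infty$. By \eqref{rigid}, and since $\theta_{k+1}-\theta_k\to0$, both $A_k(0)+\theta_k$ and $A_{k+1}(0)+\theta_k$ converge to $\fc$ in probability. Put $f(c)=1-F_2(-c)$, so that $\P(A_1(0)>0\mid\fc)=f(\fc)$. For every $s$ that is not an atom of $\fc$, we obtain
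\[\E\big[f(\fc)\1\{\fc>s\}\big]\le\E[f(\fc)]\ \P(\fc>s).\]
The function $f$ is strictly increasing. If $0<\P(\fc>s)<1$, then
\[\E[f(\fc)\mid\fc>s]>f(s)\ge\E[f(\fc)\mid\fc\le s],\]
which contradicts the previous inequality. So $\P(\fc>s)\in\{0,1\}$ for a dense set of $s$, and $\fc$ is a constant.

Finally, the definition of $m$ gives $\P(A_1^N(0)>0)<1/2\le\P(A^N_1(0)\ge0)$. In the limit $F_2(-\fc)=1/2$, so $\fc=-\fm$.
\end{proof}

\subsection{Proofs of the corollaries}

\begin{proof}[Proof of Corollary \ref{area}]
Condition \eqref{linear} holds if $m/h\to\infty$, so we prove this. Fix $k\ge1$ and $\delta,L>0$. For large $N$ we have $d\ge k$. Condition on the walks of index greater than $k$ and on all the walks at times outside $(-\tau,\tau)$.

All the walks are positive. By Lemma \ref{mono}, the top $k$ walks therefore dominate the system with no wall and no floor, with potential $\lambda x$ on all of $\Z$, and with both endpoints of the $i$th walk at $-\lceil\delta hi\rceil$. Lemma \ref{window} with $M=1$ gives
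\[\limsup_{N\to\infty}\P\big(X_1^N(0)\le Lh\big)\le\Q[1;\ba,\ba,-\infty]\big(B_1(0)\le L\big),\qquad\ba=(-\delta,\dots,-k\delta).\]
Let $\delta\downarrow0$. By the Karlin--McGregor formula, the law of $(B_i(0)+1)_{i\le k}$ converges to the GUE eigenvalue law, with density proportional to $\prod_{i<j}(x_i-x_j)^2e^{-\sum x_i^2/2}$. Its largest point tends to infinity in probability as $k\to\infty$. Hence $\P(X^N_1(0)\le Lh)\to0$ for every $L$, and $m/h\to\infty$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{power}]
The constants $c,C>0$ below do not depend on $N$ and may change from line to line. We have $X_1(0)-X_d(0)\ge d-1$, and $X_1(0)$ and $-X_d(0)$ have the same law. Hence $m\ge(d-1)/2\ge cN$.

For an upper bound, use the notation of Lemma \ref{chain}. Evaluating $K$ on the diagonal at $x=(d,\dots,1)$ gives $\Lambda\ge e^{-CN}$. Since $v\le1$ and $\phi\le1$, we have $\Lambda\phi=K\phi\le v$. Thus
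\[\P(X(0)=x)\le e^{CN}\prod_{i\le d}e^{-U(x_i)}.\]
Also $\sum_{x\in\Z}e^{-U(x)/2}\le CN$. Summing over ordered $x$, we get for $y>0$ that
\[\P(X_1(0)\ge y)\le e^{CN}\,\frac{(CN)^{d}}{(d-1)!}\,e^{-U(y)/2}\le e^{CN-(y/N)^\kappa/2}.\]
So $m\le CN^{1+1/\kappa}$.

It follows that $c/N\le\lambda\le CN^{-1/\kappa}$. In particular $\lambda\to0$, and $\lambda^{-1/3}=O(N^{1/3})=o(m)$. Since $U$ is a power function, this gives \eqref{linear}.
\end{proof}

\section{Proof of the result about walks in a window}\label{windowproof}

\begin{proof}[Proof of Lemma \ref{window}]
Let $Y_1,\dots,Y_k$ be independent random walk bridges with step distribution $p$, from $h\ba_N$ at time $-M\tau$ to $h\bb_N$ at time $M\tau$. Put $B^N(t)=h^{-1}Y(\tau t)$. By \eqref{scales} and the invariance principle for bridges \cite{Liggett}, $B^N$ converges in distribution to a family $B$ of independent Brownian bridges from $\ba$ to $\bb$, of variance $2$ per unit time. We may assume that the convergence is almost sure. With respect to the law of $B^N$, the measure $\Q_N[V_N;\ba_N,\bb_N,g_N]$ has density proportional to $W_NR_N$, where
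\[W_N=\exp\Big(-\sum_{i\le k}\sum_{|t|<M\tau}V_N(Y_i(t))\Big),\qquad R_N=\prod_{i\le k}\prod_{|t|<M\tau}\chi\big(Y_i(t)-Y_{i+1}(t)\big).\]

The increments of $V_N$ are monotone and $\lambda h\tau\to1$. Hence $\tau V_N(y)-\gamma y/h\to0$ uniformly on every range $|y|\le Lh$. It follows that almost surely
\[W_N\to W=\exp\Big(-\gamma\sum_{i\le k}\int_{-M}^MB_i(t)\,dt\Big).\]

Convexity gives $V_N(y)\ge y\nabla V_N(0)$ for all $y$. So $W_N\le\exp(C\max_{i,t}|B_i^N(t)|)$ for large $N$. By the local limit theorem, the first half of each bridge has bounded density with respect to an unconditioned walk, and so does the time reversal of its second half. The distribution $p$ is log-concave, so it has an exponential moment. Doob's inequality then shows that $\E W_N^2$ is bounded for large $N$. In particular the $W_N$ are uniformly integrable, and $W_NR_N$ has finite mean.

Set $B_{k+1}=g$ and $E=\{B_1>\dots>B_{k+1}\text{ on }[-M,M]\}$. The endpoints are strictly ordered. So $\P(E)>0$, and almost surely none of the minima $\min_t(B_i(t)-B_{i+1}(t))$ equals $0$. These are standard properties of Brownian bridges, see \cite[Section 2]{CH}. If all the minima are positive, then $R_N=1$ for large $N$, because $h\to\infty$. If one of them is negative, then $R_N=0$ for large $N$. Thus $R_N\to\1_E$ almost surely.

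For every bounded continuous $f$ we conclude that
\[\frac{\E[f(B^N)W_NR_N]}{\E[W_NR_N]}\to\frac{\E[f(B)W\1_E]}{\E[W\1_E]}.\]
By the Cameron--Martin formula, reweighting the bridges by $W$ has the same effect as adding $\gamma(t^2-M^2)$ to each of them. So the limit is $\Q[\gamma;\ba,\bb,g](f)$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ACH} A. Aggarwal, I. Corwin and M. Hegde. Scaling limit of the colored ASEP and stochastic six-vertex models. arXiv:2403.01341.

\bibitem{AH} A. Aggarwal and J. Huang. Strong characterization for the Airy line ensemble. arXiv:2308.11908.

\bibitem{AD} R. Ahlswede and D. E. Daykin. An inequality for the weights of two families of sets, their unions and intersections. \emph{Z. Wahrsch. Verw. Gebiete} 43 (1978).

\bibitem{BS} J. Baik and T. M. Suidan. Random matrix central limit theorems for nonintersecting random walks. \emph{Ann. Probab.} 35 (2007).

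\bibitem{CH} I. Corwin and A. Hammond. Brownian Gibbs property for Airy line ensembles. \emph{Invent. Math.} 195 (2014).

\bibitem{DNV} D. Dauvergne, M. Nica and B. Vir\'ag. Uniform convergence to the Airy line ensemble. \emph{Ann. Inst. Henri Poincar\'e Probab. Stat.} 59 (2023).

\bibitem{DFW} D. Denisov, W. FitzGerald and V. Wachtel. Ordered random walks and the Airy line ensemble. arXiv:2411.17827.

\bibitem{DW} D. Denisov and V. Wachtel. Random walks in cones. \emph{Ann. Probab.} 43 (2015).

\bibitem{DS} E. Dimitrov and C. Serio. Uniform convergence of Dyson Ferrari--Spohn diffusions to the Airy line ensemble. \emph{Ann. Inst. Henri Poincar\'e Probab. Stat.} 61 (2025).

\bibitem{Dyson} F. J. Dyson. A Brownian-motion model for the eigenvalues of a random matrix. \emph{J. Math. Phys.} 3 (1962).

\bibitem{FPS} P. L. Ferrari, M. Pr\"ahofer and H. Spohn. Fluctuations of an atomic ledge bordering a crystalline facet. \emph{Phys. Rev. E} 69 (2004).

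\bibitem{FSh} P. L. Ferrari and S. Shlosman. The Airy$_2$ process and the 3D Ising model. \emph{J. Phys. A} 56 (2023).

\bibitem{FS} P. L. Ferrari and H. Spohn. Step fluctuations for a faceted crystal. \emph{J. Stat. Phys.} 113 (2003).

\bibitem{GH} S. Ganguly and M. Hegde. Sharp upper tail behavior of line ensembles via the tangent method. arXiv:2208.08922.

\bibitem{HRS} C. Hoffman, D. Rizzolo and E. Slivken. Scaling limits of permutations avoiding long decreasing sequences. arXiv:1911.04982.

\bibitem{Holley} R. Holley. Remarks on the FKG inequalities. \emph{Comm. Math. Phys.} 36 (1974).

\bibitem{IVW} D. Ioffe, Y. Velenik and V. Wachtel. Dyson Ferrari--Spohn diffusions and ordered walks under area tilts. \emph{Probab. Theory Related Fields} 170 (2018).

\bibitem{Joh} K. Johansson. The arctic circle boundary and the Airy process. \emph{Ann. Probab.} 33 (2005).

\bibitem{Liggett} T. M. Liggett. An invariance principle for conditioned sums of independent random variables. \emph{J. Math. Mech.} 18 (1968).

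\bibitem{LZ} T. J. Lyons and W. Zheng. A crossing estimate for the canonical process on a Dirichlet space and a tightness result. \emph{Ast\'erisque} 157--158 (1988).

\bibitem{Murota} K. Murota. \emph{Discrete Convex Analysis}. SIAM, 2003.

\bibitem{PS} M. Pr\"ahofer and H. Spohn. Scale invariance of the PNG droplet and the Airy process. \emph{J. Stat. Phys.} 108 (2002).

\bibitem{Sos} A. Soshnikov. Gaussian fluctuation for the number of particles in Airy, Bessel, sine, and other determinantal random point fields. \emph{J. Stat. Phys.} 100 (2000).

\bibitem{TW} C. A. Tracy and H. Widom. Level-spacing distributions and the Airy kernel. \emph{Comm. Math. Phys.} 159 (1994).

\end{thebibliography}

\end{document}
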